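\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{otheorem}[lemma]{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[lemma]{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\balls}{\mathcal{B}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\val}{\operatorname{val}}

\begin{document}
\title[Spheres of bounded area]{Homotopy and isotopy of 2-spheres of bounded area in 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 53C23, 57K30, 57K18}

\begin{abstract}
Let $S_0$ and $S_1$ be embedded $2$-spheres in a closed Riemannian $3$-manifold $M$ which are homotopic through spheres of area less than $A$. We ask whether they are isotopic through such spheres, in analogy with a theorem of Chambers and Liokumovich for curves on surfaces. We show that this fails, for some metric, on every $M$ which is not simply connected: the isotopy may need area almost $5A/4$, and almost $2A$ when $\pi_1(M)$ is infinite. The homotopies in these examples lift to isotopies in $M\times\R$. For homotopies with this property we prove, using Khovanov homology, that the answer is affirmative for every metric on the $3$-sphere.
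\end{abstract}
\maketitle

Let $M$ be a closed Riemannian $3$-manifold, and let $S_0$ and $S_1$ be embedded $2$-spheres in $M$. All maps are smooth, the area of a map is counted with multiplicity, and embedded spheres are regarded as unoriented submanifolds. When $M$ is orientable, a theorem of Laudenbach \cite{La}, combined with the Poincar\'e conjecture \cite{MT}, says that $S_0$ and $S_1$ are isotopic as soon as they are homotopic.

The corresponding fact for curves on surfaces is due to Baer and Epstein \cite{Ep}. Chambers and Liokumovich found that it holds with no loss of length \cite[Theorems 1.1 and $1.1'$]{CL}.

\begin{theorem}[Chambers--Liokumovich]
\label{curves}
Suppose that two simple closed curves on a Riemannian surface are homotopic through closed curves of length less than $L$. Then, as unoriented curves, they are isotopic through simple closed curves of length less than $L$.
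\end{theorem}

This raises the same problem for Laudenbach's theorem. We are not aware of an earlier answer for any closed $3$-manifold.

\begin{question}
\label{question}
If $S_0$ and $S_1$ are homotopic through maps of area less than $A$, are they isotopic through embedded spheres of area less than $A$?
\end{question}

The question matters in min-max theory, where the width of a $3$-sphere is defined by maps of spheres in the work of Colding and Minicozzi \cite{CM}, and by embedded spheres in that of Simon and Smith (see \cite{CD, MN}). For the $2$-sphere, sweepouts by singular curves were converted to sweepouts by simple curves in \cite{CL2}. It is pointed out there, following Freedman, that such a conversion in a homotopy $3$-sphere implies the Poincar\'e conjecture.

Let us call a homotopy $f_t\colon S^2\to M$ \emph{liftable} if there is a smooth family of functions $h_t\colon S^2\to\R$ such that $(f_t,h_t)\colon S^2\to M\times\R$ is an embedding for every $t$. Our results are as follows.
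\begin{enumerate}
\item
The answer to Question \ref{question} is negative. On every closed $3$-manifold which is not simply connected, there is a metric for which it fails by any prescribed factor less than $5/4$, and by any prescribed factor less than $2$ if the fundamental group is infinite. The homotopy can be taken to be liftable (Theorem \ref{counter}).
\item
For every metric on $S^3$ and every liftable homotopy, the answer is affirmative (Theorem \ref{positive}). Hence $S^3$ is the only closed $3$-manifold with this property.
\item
The Simon--Smith width of a $3$-sphere does not decrease when liftable sweepouts of odd degree are admitted as competitors (Theorem \ref{width}).
\end{enumerate}
We do not settle Question \ref{question} for non-liftable homotopies in $S^3$. Nor do we know whether, in a general manifold, the loss is bounded by a universal factor.

Chambers and Liokumovich prove Theorem \ref{curves} by counting, modulo $2$, the ways to smooth a singular curve into a connected simple one. Theorem \ref{positive} carries their idea up one dimension. The rule for smoothing a singular surface at its triple points and branch points is supplied by Bar-Natan's version of Khovanov homology \cite{BN}. His relations were first applied to surfaces in $3$-manifolds by Asaeda and Frohman \cite{AF}.

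\section{Manifolds with non-trivial fundamental group}

This section is devoted to the negative answer.

\begin{theorem}
\label{counter}
Let $k,n\ge 2$ be integers, let $M$ be a closed connected $3$-manifold whose fundamental group has at least $k$ elements, and let
\[
1<\lambda<1+\frac{(k-1)(n-1)}{n(k+n-2)}.
\]
Then there are a Riemannian metric on $M$, a number $A>0$ and embedded spheres $S_0,S_1$, each bounding a ball, with the following properties.
\begin{enumerate}[\indent \rm (1)]
\item $S_0$ and $S_1$ are joined by a liftable homotopy through maps of area less than $A$.
\item Every isotopy from $S_0$ to $S_1$ passes through a sphere of area greater than $\lambda A$.
\end{enumerate}
\end{theorem}

The bound on $\lambda$ is $5/4$ for $k=n=2$, and it tends to $2$ when $k=n^2\to\infty$. In the construction, a sphere visits one ball of $M$ in $k$ homotopically different ways. By letting the visits cross each other, a singular sphere saves area, which it then spends on passing an obstacle. An embedded sphere cannot make this saving.

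We first fix some terminology. Let $Q$ be either $S^3$ or an open $3$-ball, with a smooth metric which is allowed to be positive semi-definite. A \emph{region} is a compact $3$-dimensional submanifold $N\subset Q$ whose boundary is a non-empty union of spheres, and we write $|N|$ for the area of $\partial N$. An \emph{$A$-isotopy} is an isotopy through regions with $|N|<A$. We denote by $\balls(A)$ the set of $A$-isotopy classes of balls. Corners are rounded without comment; this changes the areas in a compact family by an arbitrarily small amount.

Suppose that $|N|<A$. A \emph{joining arc} is an embedded arc $\alpha$ which meets $\partial N$ transversely, exactly in its two endpoints, and whose endpoints lie on different components of $\partial N$. We obtain a region $N_\alpha$ by adding a thin tubular neighbourhood of $\alpha$ to $N$ if $\alpha$ lies outside $N$, and by removing one if $\alpha$ lies inside. When the tube is thin enough, $|N_\alpha|<A$ and the $A$-isotopy class of $N_\alpha$ does not depend on the tube. The next proposition will be proved in Section \ref{tubes}.

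\begin{proposition}
\label{kappa}
There is a map $\kappa$ from the set of regions with $|N|<A$ to $\balls(A)$ such that
\begin{enumerate}[\indent \rm (1)]
\item $\kappa$ sends each ball to its own class;
\item $\kappa$ is invariant under $A$-isotopy;
\item $\kappa(N_\alpha)=\kappa(N)$ for every joining arc $\alpha$;
\item $\kappa(N)$ does not change when a sufficiently small ball about a point of $Q\setminus\partial N$ is added to or removed from $N$.
\end{enumerate}
\end{proposition}

We now construct the metric. Set
\[
m=kn,\qquad a=\frac{n-1}{k-1},\qquad E=2m(1+a),\qquad E'=E+2k(n-1).
\]
The upper bound for $\lambda$ in the theorem is $E'/E$. Fix $A$ with $E<A<E'/\lambda$.

Take a closed ball $\Omega\subset M$. We identify its interior with $\R^3$, viewed as the result of rotating a closed half-plane $P$ about its boundary line, the \emph{axis}. The rotated copies of $P$ are called \emph{pages}. Choose a point $o\in\Int P$ and points $p_1,\dots,p_m$ in counterclockwise order on a small circle about $o$. The \emph{colour} $c(i)\in\{1,\dots,k\}$ of an index $i\ge1$ is its residue modulo $k$. For $1\le i\le m$, let $\gamma_i$ be the boundary of a thin regular neighbourhood of the segment $op_i$. Let $\beta$ be a circle about $o$ enclosing $\gamma_1,\dots,\gamma_m$, and let $\gamma_0\subset\Int P$ be a larger circle about $o$. Finally, choose disjoint arcs $\alpha_1,\dots,\alpha_m$, where $\alpha_i$ runs radially outwards from $p_i$ across $\gamma_i$, $\beta$ and $\gamma_0$, and then continues outside $\gamma_0$ to the axis.

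Consider the link in $\Omega$ with the following components and weights.
\begin{enumerate}[(a)]
\item The circles $L_0,L_1,\dots,L_m$ traced out by $o,p_1,\dots,p_m$ under the rotation, with $w(L_i)=E'/2$.
\item Copies $K_0,\dots,K_m$ of $\gamma_0,\dots,\gamma_m$ placed in distinct pages, with $w(K_0)=1$ and $w(K_i)=a$ for $i\ge1$.
\item A small round circle $J$ far from everything else, with $w(J)=k(n-1)$.
\end{enumerate}
Give the components $\Gamma$ disjoint open tubular neighbourhoods $T_\Gamma\cong S^1\times\R^2$, thin compared with the finitely many figures used below. The circles $S^1\times\{y\}$ are called the \emph{fibres} of $\Gamma$. We choose the product structures so that each fibre of $K_j$ lies in a page, and so that any two fibres of $L_i$, and any two fibres of $J$, have linking number $\pm1$. We may assume that the fibres of $J$ are so close to $J$ in the $C^2$-topology that one linear function $\ell$ has exactly two critical points on each of them.

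Let $\pi_\Gamma$ be a smooth map from $M$ to the round sphere of area $w(\Gamma)$ which sends $M\setminus T_\Gamma$ to a point, and which on $T_\Gamma$ is the projection to $\R^2$ followed by a diffeomorphism onto the complement of that point. Let $g_0$ be the sum of the pull-backs of the round metrics. This is a positive semi-definite metric on $M$. By the area formula, the $g_0$-area of a surface $S$ is
\begin{equation}
\label{mean}
\sum_\Gamma w(\Gamma)\cdot\bigl(\text{the mean number of points in which $S$ meets a fibre of }\Gamma\bigr).
\end{equation}
Until the last paragraph of this section, areas are measured with $g_0$.

Call a finite forest $\tau\subset P\setminus\{o\}$ \emph{admissible} if it meets the axis only in endpoints, each of its components meets the axis, and it crosses the curves $\gamma_j$ transversely away from its vertices. Rotating a thin regular neighbourhood of $\tau$ gives a region $N(\tau)$, and \eqref{mean} shows that
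\begin{equation}
\label{forest}
|N(\tau)|=2\sum_{j=0}^m w(K_j)\,\#(\tau\cap\gamma_j).
\end{equation}

\begin{lemma}
\label{cut}
Let $e$ be a short open subarc of an edge of $\tau$, away from the points $p_i$, such that $\tau$ and $\tau\setminus e$ are both admissible. Let $N'$ be a region disjoint from $N(\tau)$, or the empty set, and suppose that $|N(\tau)\cup N'|<A$. Then $\kappa(N(\tau)\cup N')=\kappa(N(\tau\setminus e)\cup N')$.
\end{lemma}

\begin{proof}
We leave $N'$ fixed throughout. Write $N(\tau)=N(\tau\setminus e)\cup(R\times S^1)$, where $R\subset P$ is a rectangle thickening $e$ and $S^1$ is the circle of angles. For a closed arc $I\subset S^1$, put $N_I=N(\tau\setminus e)\cup(R\times I)$. The boundary of $N_I$ consists of a part of $\partial N(\tau)$, parts of the two annuli traced out by the ends of $R$, and two copies of $R$. The annuli miss all the $T_\Gamma$. The copies of $R$ meet only the $T_{K_j}$, and $\pi_{K_j}$ has rank at most $1$ on a page. Thus $|N_I|\le|N(\tau)|$, and varying $I$ is an $A$-isotopy.

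When $I$ is very short, $R\times I$ is a tube of small lateral area about an arc parallel to $e$. This arc joins two different components of $N(\tau\setminus e)$. When $I$ is almost all of $S^1$, the region $N_I$ is $N(\tau)$ minus a tube of small lateral area about an arc crossing $e$. This too is a joining arc, because $e$ lies on a path in $\tau$ with both ends on the axis, and such a path separates $P$. Both tubes can be made thinner while their area stays small, so Proposition \ref{kappa} applies.
\end{proof}

Choose disjoint $1$-handles $H_2,\dots,H_k$ in $M\setminus\Int\Omega$, attached to $\Omega$, whose cores represent distinct non-trivial elements of $\pi_1(M)$. Take $k$ copies $\Omega_1,\dots,\Omega_k$ of $\Omega$, and attach $H_c$ to $\Omega_1$ by its first foot and to $\Omega_c$ by its second foot. The interior $Q$ of the resulting space is an open ball. It comes with an immersion $\iota\colon Q\to M$, and we give it the metric $\iota^*g_0$. If $h\colon Q\to\R$ is a smooth function equal to $c$ on $\Omega_c$, then $(\iota,h)$ is injective. Therefore $\iota$ carries every isotopy of spheres in $Q$ to a liftable homotopy in $M$ with the same areas.

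Let $N_0\subset Q$ be the union of the $m$ balls $N(\alpha_i)$, where $N(\alpha_i)$ is placed in $\Omega_{c(i)}$. Let $N_1$ be the union of $N_0$ and a box in $\Omega_1$ which contains $T_J$ in its interior and meets no other $T_\Gamma$. By \eqref{forest}, we have $|N_0|=|N_1|=E$. The map $\iota$ embeds $N_1$, since the $\alpha_i$ are disjoint. For $j=0,1$, connect the components of $N_j$ by thin tubes to obtain a ball $B_j$ whose class is $\kappa(N_j)$. By general position we can choose the tubes so that $\iota$ embeds $B_j$, and so that their images miss all the $T_\Gamma$. We put $V_j=\iota(B_j)$ and $S_j=\partial V_j$.

\begin{proposition}
\label{upper}
The spheres $S_0$ and $S_1$ are joined by a liftable homotopy through maps of area less than $A$.
\end{proposition}

\begin{proof}
It is enough to show that $\kappa(N_0)=\kappa(N_1)$. For each colour $c$, let $\tau_c$ be the tree formed by the $n$ arcs $\alpha_i$ of colour $c$ and the subarc of $\beta$ running counterclockwise from the first of them to the last. Since $\beta$ misses the $\gamma_j$, we have $|N(\tau_c)|=2n(1+a)$. Cutting $\tau_c$ once between each two consecutive arcs $\alpha_i$ of colour $c$ leaves these arcs with some whiskers attached, and the whiskers can be retracted with no change of area. By Lemma \ref{cut}, we may therefore replace $N_0\cap\Omega_c$ by $N(\tau_c)$ without changing $\kappa$.

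Now cut $\tau_c$ instead at $n-1$ of its $n$ crossings with $\gamma_0$, and do this for every $c$. By Lemma \ref{cut} again, we arrive at a region $N^*$ with
\[
\kappa(N^*)=\kappa(N_0),\qquad |N^*|=E-2k(n-1).
\]
Add a small ball in $\Omega_1$ near $J$, and enlarge it to the box about $T_J$ through boxes in which the only face meeting $T_J$ lies in a level plane of $\ell$. Such a face meets each fibre of $J$ at most twice, so the total area never exceeds $|N^*|+2w(J)=E$. Undoing the passage from $N_0$ to $N^*$ brings us to $N_1$.
\end{proof}

We turn to the lower bound. Let $\tilde M$ be the universal cover of $M$, and regard $\Omega$, with the link in it, as a subset of $\tilde M$ by choosing one lift. Linking numbers are defined in $\tilde M$, and two closed curves on opposite sides of the boundary of a ball have linking number $0$.

\begin{lemma}
\label{count}
Let $W^1,\dots,W^k$ be disjoint balls in $\tilde M$. Suppose that there are fibres $L_i'$ of $L_i$ such that $L_i'\subset\Int W^{c(i)}$ for $i\ge1$, while $L_0'$ misses all the balls. Let $K_j'$ be a fibre of $K_j$ transverse to the spheres $\partial W^c$, and put $\nu_c(j)=\#(K_j'\cap\partial W^c)$. Then
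\[
\sum_{j=0}^m w(K_j)\sum_{c=1}^k\nu_c(j)\ge E.
\]
\end{lemma}

\begin{proof}
For $i\ge1$, both $K_i'$ and $K_0'$ have linking number $\pm1$ with $L_0'$ and with $L_i'$. Hence neither of them lies on one side of $\partial W^{c(i)}$, and so
\begin{equation}
\label{two}
\nu_{c(i)}(i)\ge2,\qquad \nu_c(0)\ge2
\end{equation}
for all $i\ge1$ and all $c$. We claim that for any two distinct colours $c$ and $d$, one of the following holds.
\begin{enumerate}[(i)]
\item For some index $i$ having one of these two colours, $K_i'$ meets the sphere of the other colour in at least $4$ points.
\item $\nu_c(0)\ge2n$ and $\nu_d(0)\ge2n$.
\end{enumerate}

Let $i_1<\dots<i_{2n}$ be the indices of colour $c$ or $d$; their colours alternate. Let $Y$ be the complement in $\tilde M$ of $L_0',L_{i_1}',\dots,L_{i_{2n}}'$. Take a base point on a very small circle about $o$ in a page, between the segments $op_m$ and $op_1$, and let $z\in\pi_1(Y)$ be the class of this circle. Let $x_s$ be the class of the loop which follows the circle counterclockwise to the segment $op_{i_s}$, runs along the segment, goes once around $p_{i_s}$, and returns by the same way. All circles are oriented counterclockwise. These elements are meridians of the deleted curves, and hence are non-trivial. Up to conjugacy, $K_{i_s}'$ represents $x_sz$, and $K_0'$ represents $u=x_1x_2\cdots x_{2n}z$.

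Let $\mathcal T$ be the tree dual to the lifts of $\partial W^c\cup\partial W^d$ in the universal cover of $Y$. Its edges are coloured $c$ or $d$. Each edge joins a vertex of its own colour to an uncoloured vertex, which corresponds to the outside of the two balls. Edge stabilisers are trivial, so a non-trivial element fixes at most one vertex. Thus $z$ fixes a unique vertex $v$, which is uncoloured, and $x_s$ fixes a unique vertex $v_s$, which has colour $c(i_s)$. A closed curve representing a hyperbolic element meets each of the two spheres at least as often as edges of that colour occur in one period of the axis.

One period of the axis of $x_sz$ consists of the segment $[v,v_s]$ and a translate of it. If some $[v,v_s]$ passes through a vertex of the colour opposite to $c(i_s)$, it contains two edges of that colour, and (i) follows. Otherwise, for each $s$, the geodesic $[v,x_sv]=[v,v_s]\cup x_s[v_s,v]$ has at least two edges, all of colour $c(i_s)$. Concatenate the geodesics
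\[
[v,x_1v],\quad x_1[v,x_2v],\quad\dots,\quad x_1\cdots x_{2n-1}[v,x_{2n}v].
\]
As $zv=v$, this is a path from $v$ to $uv$. The colour changes at each junction, and also where the path meets its translate by $u$. Hence there is no backtracking, and the path is one period of the axis of $u$. It contains at least $2n$ edges of each colour, which gives (ii) and proves the claim.

Let $q$ be the number of colours with $\nu_c(0)<2n$. At least $q(k-1)/2$ pairs of colours contain one of them, and (i) holds for each such pair. The intersection points provided by (i) are different for different pairs, and are not among those counted in \eqref{two}. The sum in the lemma is therefore at least
\[
\bigl(2nk-q(2n-2)\bigr)+a\bigl(2m+2q(k-1)\bigr).
\]
Since $a(k-1)=n-1$, this equals $E$.
\end{proof}

\begin{proposition}
\label{lower}
Every isotopy $S_t$ from $S_0$ to $S_1$ passes through a sphere of area at least $E'$.
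\end{proposition}

\begin{proof}
By isotopy extension, $S_t$ bounds a ball $V_t'$ which varies continuously from $V_0'=V_0$. The complement of $V_1$ is not simply connected, so $V_1'=V_1$.

Let $\Gamma$ be $J$ or one of the $L_i$. Say that $\Gamma$ is \emph{cut} at time $t$ if $S_t$ meets all its fibres. Almost every fibre is transverse to $S_t$, and then meets it in an even number of points. So if $\Gamma$ is cut, $S_t\cap T_\Gamma$ has area at least $2w(\Gamma)$. Suppose on the other hand that $\Gamma$ is never cut, and let $W_t\subset\tilde M$ be any continuous lift of $V_t'$. The fibres of $\Gamma$ which miss $S_t$ link each other, so they all lie on one side of $\partial W_t$. This side is locally constant in $t$, and hence constant.

We may assume that no $L_i$ is ever cut, because $2w(L_i)=E'$. The circle $J$ must be cut at some time $t$, because $T_J$ is disjoint from $V_0$ and contained in $V_1$.

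For each $c$, consider the lift of $\iota$ which maps $\Omega_c$ to our chosen lift of $\Omega$. Let $W^c_0$ be the image of $B_0$ under it, and continue this to a lift $W^c_t$ of $V_t'$. By the choice of the handles, these $k$ lifts are distinct, and hence disjoint. At time $0$, the tube $T_{L_i}$ lies in $W_0^{c(i)}$ for $i\ge 1$, and $T_{L_0}$ misses all the $W_0^c$. By the second paragraph, Lemma \ref{count} applies to $W^1_t,\dots,W^k_t$. Averaging it over the fibres of the $K_j$, we see from \eqref{mean} that the part of $S_t$ in $\bigcup_jT_{K_j}$ has area at least $E$. The part in $T_J$ has area at least $2w(J)=E'-E$.
\end{proof}

Finally, take any Riemannian metric $g_1$ on $M$ and put $g=g_0+\varepsilon g_1$. For small $\varepsilon>0$, the compact family of maps in Proposition \ref{upper} still has areas less than $A$. Since $g\ge g_0$, Proposition \ref{lower} remains true for $g$, and $E'>\lambda A$. Theorem \ref{counter} is proved.

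\section{Thin tubes and the light bulb trick}
\label{tubes}

Here we prove Proposition \ref{kappa}, and deduce from it a lemma needed in the next section.

\begin{proof}[Proof of Proposition \ref{kappa}]
We define $\kappa(N)$, and verify (2) and (3), by induction on the number of components of $\partial N$. If $\partial N$ is connected, then $N$ is a ball by Alexander's theorem, and (1) is the definition. Otherwise there is a joining arc $\alpha$, and we put $\kappa(N)=\kappa(N_\alpha)$. An $A$-isotopy of $N$ extends to an ambient isotopy carrying $\alpha$ along, and by compactness a sufficiently thin tube keeps the area below $A$ throughout. So it only remains to show that $\kappa(N_\alpha)=\kappa(N_{\alpha'})$ for any two joining arcs $\alpha$ and $\alpha'$.

Suppose first that they join the same two spheres. Since every sphere separates $Q$, both arcs lie in the closure $X$ of one component of $Q\setminus\partial N$. This manifold is simply connected, so the arcs are properly homotopic in $X$. Thus they differ by proper isotopies and crossing changes. A crossing change is also achieved by an isotopy: slide one strand along the arc to its end, and pass it over the boundary sphere there. Hence $\alpha$ and $\alpha'$ are properly isotopic in $X$, and $N_\alpha$ is $A$-isotopic to $N_{\alpha'}$.

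Suppose next that they join different pairs of spheres. After a perturbation they are disjoint. Then $\alpha'$ is a joining arc for $N_\alpha$, and $\alpha$ is one for $N_{\alpha'}$. By induction, $\kappa(N_\alpha)$ and $\kappa(N_{\alpha'})$ both equal the value of $\kappa$ on the region with both tubes.

For (4), join the small ball to $\partial N$ by a thin tube. Together they form a thin finger, which can be retracted by an $A$-isotopy.
\end{proof}

Now let $Q=S^3$ carry a Riemannian metric, and write $B(x,r)$ for open metric balls. There are constants $r_0,C>0$ with the following property. For $r\le r_0$ and $x\in S^3$, there is a smooth family of diffeomorphisms $\varphi_s$ ($0<s\le1$), supported in $B(x,2r)$, such that $\varphi_1$ is the identity, $\varphi_s$ is multiplication by $s$ in normal coordinates on $B(x,r)$, and no $\varphi_s$ expands area by a factor greater than $C$. Indeed, one can take radial maps with a uniform Lipschitz constant. We refer to $\varphi_s$ as the \emph{contraction} at $x$.

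\begin{lemma}
\label{local}
Let $r\le r_0$, and let $N$ and $N'$ be regions which agree outside a compact subset of $B(x,r)$, and whose boundaries are not contained in $B(x,r)$. Suppose that
\begin{equation}
\label{margin}
|N|+C\Area(\partial N\cap B(x,2r))<A,
\end{equation}
and that the same holds for $N'$. Then $\kappa(N)=\kappa(N')$.
\end{lemma}

\begin{proof}
By \eqref{margin}, the contraction at $x$ gives $A$-isotopies of $N$ and $N'$. Moreover, if a compact family of regions agrees with $N$ outside $B(x,r)$, then its image under $\varphi_s$ has areas less than $A$ for all small $s$. Hence any finite sequence of isotopies and tubings inside $B(x,r)$ preserves $\kappa$ once we have contracted enough, whatever areas it involves.

Take a closed concentric ball $D\subset B(x,r)$ whose interior contains the compact set and whose boundary is transverse to $\partial N$. By the loop theorem, finitely many compressions in $D$ turn $\partial N\cap D$ into a union of discs and spheres. Each compression splits a component of $\partial N$ in two, so it is the inverse of a tubing along a joining arc. The spheres in $D$ can then be shrunk and discarded, innermost first, by Proposition \ref{kappa}(4). Treat $N'$ in the same way. The two resulting systems of discs have the same boundary, and are therefore isotopic in $D$ relative to $\partial D$.
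\end{proof}

\section{Homotopies in the 3-sphere}

We now prove the affirmative result, in a form which also keeps track of the sides of the spheres.

\begin{theorem}
\label{positive}
Give $S^3$ any Riemannian metric. Let $f_t\colon S^2\to S^3$ $(0\le t\le1)$ be a liftable homotopy through maps of area less than $A$, with $f_0$ and $f_1$ embeddings. Let $B_0$ and $B_1$ be balls bounded by $f_0(S^2)$ and $f_1(S^2)$, chosen so that the cycle formed by $B_0$, $B_1$ and the trace of the homotopy is zero in $H_3(S^3;\F)$. Then $B_0$ and $B_1$ are $A$-isotopic.
\end{theorem}

We recall the description of knotted surfaces by movies. Identify the complement of two poles in $S^3$ with $S^2\times(0,1)$, and call the second coordinate the height. Let $(f,h)$ be a generic embedding of a closed oriented surface in $S^3\times\R$. The image of $f$ misses the poles, and meets each level sphere, with finitely many exceptions, in a link diagram whose crossings are determined by $h$. At each exceptional height the diagram undergoes one \emph{event}: a birth, a death, a saddle, or a Reidemeister move. An event takes place in an arbitrarily small \emph{cylinder} $D\times I$, where $D\subset S^2$ is a disc and $I$ is an interval of heights. This family of diagrams is the \emph{movie} of $(f,h)$. It begins and ends with the empty diagram.

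\begin{otheorem}[Carter--Saito \cite{CS}, Carter--Rieger--Saito \cite{CRS}]
\label{movie}
During a generic isotopy which avoids the poles, the movie varies by isotopy except at finitely many times. At each of these, either two distant events exchange their heights, or one of a finite list of \emph{movie moves} takes place. Over a sufficiently short time interval, a movie move is confined to an arbitrarily small cylinder.
\end{otheorem}

This is usually stated for diagrams in the plane. It comes from a classification of multi-germs at a point, and so holds for diagrams on $S^2$ as well.

For a tangle diagram in a disc, Bar-Natan considers the complex whose terms are the smoothings of the diagram. Its differential $d$ is the sum of the saddle cobordisms which change the smoothing of one crossing from type $0$ to type $1$. Morphisms are matrices of linear combinations of cobordisms in a cylinder. We take coefficients in $\F$, so that no signs occur and his relations read as follows.
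\begin{enumerate}[(R1)]
\item A cobordism which has a sphere or a torus as a component is zero.
\item Given four discs on a cobordism, let $X_{ij}$ be the result of replacing the $i$-th and $j$-th discs by a tube. Then $X_{12}+X_{34}+X_{13}+X_{24}=0$.
\end{enumerate}

\begin{otheorem}[Bar-Natan {\cite[Sections 4 and 8]{BN}}]
\label{barnatan}
Modulo these relations, each event induces a chain map between the complexes of the tangle diagrams at the bottom and the top of its cylinder. For a birth, a death or a saddle, this map is the cobordism itself. The two sides of each movie move induce chain homotopic maps between the complexes of the tangle diagrams involved.
\end{otheorem}

We begin the proof of Theorem \ref{positive} by fixing constants. Choose $\delta>0$ with $\Area(f_t)<A-2\delta$ for all $t$. No $f_t$ is constant, and the area measure of $f_t$ in $S^3$ has no atoms. By compactness, there is $r\le r_0$ such that each $f_t(S^2)$ has diameter greater than $4r$, and such that the part of $f_t$ lying over any closed ball of radius $2r$ has area less than $\delta/C$. These conditions are open, so we may perturb the isotopy $(f_t,h_t)$ to be generic. Then, in addition to the changes in Theorem \ref{movie}, there are finitely many times at which a single embedded sheet crosses a pole.

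Say that a region is \emph{close to $f_t$} if its boundary lies in $f_t(S^2)$ except for a part of area less than $\delta/(1+C)$. Such a region satisfies \eqref{margin} for every $x$.

The sum of $B_0$ and the trace of the homotopy up to time $t$ is a chain modulo $2$ with boundary $f_t$. Call a point of $S^3\setminus f_t(S^2)$ \emph{black} if this chain has odd degree there. The black set lies on exactly one side of each sheet.

Take finitely many disjoint small cylinders which contain all the events of $(f_t,h_t)$ and whose sides meet the diagrams transversely, away from crossings. Outside the cylinders, the singular set of $f_t(S^2)$ consists of disjoint double arcs. A \emph{state} is a pair $(\Sigma,X)$ of the following kind. The surface $\Sigma$ is obtained from the part of $f_t(S^2)$ outside the cylinders by smoothing each double arc, in one of the two ways, within a thin neighbourhood. The \emph{filling} $X$ consists of one abstract compact surface for each cylinder, whose boundary is identified with the part of $\partial\Sigma$ on that cylinder.

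If $\Sigma\cup X$ is a sphere, then $\Sigma$ is planar, and capping it off by disjoint discs in the cylinders gives a union of embedded spheres. Let $N(\Sigma)$ be the region which they bound on the black side. We define the \emph{value} of a state, in the $\F$-vector space with basis $\balls(A)$, by
\[
\val(\Sigma,X)=
\begin{cases}
\kappa(N(\Sigma)) & \text{if $\Sigma\cup X$ is homeomorphic to $S^2$},\\
0 & \text{otherwise},
\end{cases}
\]
and extend it linearly. Each cap can be taken parallel to a disc in the boundary of its cylinder. In each argument below the number of caps is bounded independently of the size of the cylinders. So we can, and do, take the cylinders and the smoothing neighbourhoods so small that every $N(\Sigma)$ is close to $f_t$ and has boundary of diameter greater than $2r$, and that each cylinder lies in a ball of radius $r$.

\begin{lemma}
\label{value}
The value has the following properties.
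\begin{enumerate}[\indent \rm (1)]
\item It does not depend on the caps, and it is unchanged when $t$, the cylinders and $\Sigma$ vary continuously.
\item It is unchanged when a small cylinder is introduced, or several cylinders are enclosed in one small cylinder, provided that the part of $\Sigma$ inside the new cylinder is transferred to the filling.
\item It respects the relations {\rm (R1)} and {\rm (R2)} in each cylinder.
\end{enumerate}
\end{lemma}

\begin{proof}
A change of caps in one cylinder, or a change as in (2), preserves the abstract surface $\Sigma\cup X$ and alters $N(\Sigma)$ only inside one ball of radius $r$. Hence Lemma \ref{local} applies. A continuous variation gives an $A$-isotopy of $N(\Sigma)$.

In (3) the surface $\Sigma$ is fixed, so all non-zero values which occur are equal. We need only see that an even number of terms in each relation give spheres. In (R1) the closed surface is disconnected, because $\Sigma$ is non-empty. In (R2), let $G$ be the closed surface before a tube is attached. Attaching the tube between the $i$-th and $j$-th discs gives a sphere exactly when $G$ consists of two spheres and these discs lie on different ones. The pairs $12$, $24$, $43$, $31$ form a cycle, so this happens for an even number of them.
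\end{proof}

Suppose that $t$ is not one of the exceptional times. Extend the chain map of each event by the identity outside its cylinder, and compose these maps in order of height. Multiplying out the matrices expresses the composite as a sum of states. Let $\Phi(t)$ be its value.

\begin{proposition}
\label{constant}
The vector $\Phi(t)$ does not depend on $t$.
\end{proposition}

\begin{proof}
Between exceptional times, this is Lemma \ref{value}(1). When two distant events exchange heights, the same states occur before and after, and they vary continuously. When a sheet crosses a pole, a small ball about the pole meets the surface in one embedded disc throughout. This disc contributes a single birth or death before and after, so the regions $N(\Sigma)$ again correspond by $A$-isotopies.

Now consider a movie move in a cylinder $Z$. By Lemma \ref{value}(2), we may use $Z$ in place of the cylinders inside it. The surfaces $\Sigma$ then vary continuously through the exceptional time. The two values of $\Phi$ are $\val(\Psi_+\psi\Psi_-)$ and $\val(\Psi_+\psi'\Psi_-)$, where $\psi$ and $\psi'$ are the maps induced by the two sides of the move, and $\Psi_-$ and $\Psi_+$ are the composites for the events below and above $Z$.

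By Theorem \ref{barnatan}, we have $\psi+\psi'=d_Z\eta+\eta d_Z$ for some morphism $\eta$ in $Z$, where $d_Z$ is the part of the differential belonging to the crossings in $Z$. Let $d$ be the differential of the whole diagram, each saddle being placed in a small cylinder of its own on a double arc. A crossing outside $Z$ contributes terms of equal value to $d\eta$ and $\eta d$, since its saddle can slide along the double arc. Lemma \ref{value} therefore gives
\[
\val(\Psi_+\psi\Psi_-)+\val(\Psi_+\psi'\Psi_-)
=\val(\Psi_+d\eta\Psi_-)+\val(\Psi_+\eta d\Psi_-).
\]

The factor $d$ can be moved past any event without changing the value. For the saddles on double arcs which miss the cylinder of the event, this is Lemma \ref{value}(1). For the others, enclose the event and the adjacent saddles in one cylinder, and apply Lemma \ref{value}(2) and (3) to the identity which says that the event induces a chain map. In this way we move $d$ to the top of the movie in the first term on the right, and to the bottom in the second. There the diagram is empty and $d=0$. Hence both terms vanish.
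\end{proof}

For $t=0$ and $t=1$ the diagrams have no crossings, so the composite consists of one state, the sphere $f_t(S^2)$ itself. Its black side is $B_t$. By Lemma \ref{local}, applied to one cylinder at a time, $\Phi(t)$ is the class of $B_t$ in $\balls(A)$. Proposition \ref{constant} says that these two classes coincide, which proves Theorem \ref{positive}.

\section{Sweepouts}

Regard $S^3$ as the unit sphere in $\R^4$, and put $D_t=\{x_4\le t\}$ for $-1\le t\le 1$. The \emph{Simon--Smith width} of a Riemannian metric $g$ on $S^3$ is
\[
W(g)=\inf\max_t\Area\bigl(\theta_t(\{x_4=t\})\bigr),
\]
where the infimum is over all smooth families $\theta_t$ of diffeomorphisms isotopic to the identity (see \cite{MN}).

\begin{theorem}
\label{width}
Let $f_t\colon S^2\to S^3$ $(-1\le t\le1)$ be a smooth family, with $f_{-1}$ and $f_1$ constant, which induces a map $S^3\to S^3$ of odd degree. Suppose that the family is liftable over $(-1,1)$, and that $f_t$ is an embedding for all $t\in(-1,1)$ close to $\pm1$. Then $\max_t\Area(f_t)\ge W(g)$.
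\end{theorem}

\begin{proof}
Let $A>\max_t\Area(f_t)$, and let $U_\pm$ be the ball of radius $r_0$ about the point $f_{\pm1}(S^2)$. For small $\varepsilon>0$, the sphere $f_{\pm(1-\varepsilon)}(S^2)$ bounds a ball $B_\pm\subset U_\pm$ with $(1+C)|B_\pm|<A$, and the part of the family beyond it stays in $U_\pm$. Since the degree is odd, Theorem \ref{positive} gives an $A$-isotopy from $B_-$ to the closure of $S^3\setminus B_+$.

By isotopy extension, we can write this isotopy as $\theta_t(D_t)$ with $|t|\le1/2$. Extend $\theta_t$ smoothly to $|t|\le1$ so that the spheres for $t\le-1/2$ lie in $U_-$ and those for $t\ge1/2$ lie in $U_+$. For some $\sigma>0$, the spheres with $1/2\le|t|\le1/2+\sigma$ have area less than $A/(1+C)$. For $|t|\ge1/2$, compose $\theta_t$ with the contraction $\varphi_{s(t)}$ at the centre of $U_\pm$, where $s(t)$ decreases smoothly from $1$ to a small number $s_0$ as $|t|$ runs through $[1/2,1/2+\sigma]$, and is constant afterwards. If $s_0$ is small enough, all the resulting spheres have area less than $A$. Thus $W(g)<A$, and the theorem follows.
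\end{proof}

\end{document}
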